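# Optimal posterior contraction in $L^r$-metrics, $1\le r\le\infty$, for Gaussian process and log-concave priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $L^r$-contraction rates of Giné and Nickl for Bayesian density estimation lose a power of $n$ when $r>2$. It is shown that no such loss occurs for their Gaussian process and wavelet series priors. Exact rates in every $L^r$-norm are obtained for integrated and fractional Brownian motion and for Riemann–Liouville and Matérn processes. They are minimax for $r<\infty$, and for $r=\infty$ after a logarithmic rescaling. Minimax rates are also proved for untruncated log-concave wavelet series, for every smoothness $\alpha>0$ and in every dimension. The general theorem of Giné and Nickl is brought to its sharp form, and a fixed Gaussian prior is constructed whose posterior does suffer the full polynomial loss.

## 1. Introduction

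Let $X=(X_1,\dots,X_n)$ be a sample from a density $p_0$. The theory of Ghosal, Ghosh and van der Vaart [7] gives rates at which a posterior distribution contracts to $p_0$ in Hellinger distance, and van der Vaart and van Zanten [16] worked these out for Gaussian process priors. Giné and Nickl [8] proved a general theorem for $L^r$-distances. For an $\alpha$-smooth density on $[0,1]$ and a matching prior it gives, up to logarithms, the rate

$$n^{-(\alpha-1/2+1/\bar r)/(2\alpha+1)},\qquad \bar r=\max(r,2).\tag{1}$$

The minimax rates in dimension $d$ are

$$n^{-\alpha/(2\alpha+d)}\quad(r<\infty),\qquad (\log n/n)^{\alpha/(2\alpha+d)}\quad(r=\infty).\tag{2}$$

They left open whether (1) is the true rate for their priors, and conjectured that it cannot be improved substantially without conjugacy.

Several priors have since been shown to attain (2) in the supremum norm on $[0,1]$. Castillo [3] treated histograms for $1/2<\alpha\le1$, and log-density wavelet series for $\alpha>1$. His series are truncated at an $n$-dependent level and, if Gaussian, must undersmooth by at least $1/4$. Pólya trees are studied in [4], and abstract sieve priors by Hoffmann, Rousseau and Schmidt-Hieber [10], who also discuss the limits of testing arguments. Naulet [13] obtained adaptive rates for spike-and-slab series, with an extra factor $\log n$ if $\alpha\le1/2$. For Gaussian priors of matching smoothness, optimal supremum norm rates are known in conjugate models [8, 17], and Dolera, Favaro and Giordano [6] recently obtained optimal rates in Hilbert–Sobolev norms for density estimation. The latter do not give (2) for $r=\infty$. To our knowledge, (1) has remained the best exponent available in the supremum norm for integrated Brownian motion. For Brownian motion it does not even give consistency.

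In this article we show that the priors of [8] do much better than (1), while the hypotheses of the general theorem in [8] cannot give more.

- Theorem 1 gives the rates (2) for untruncated log-concave wavelet series, for all $\alpha>0$ and all $d$. It covers the uniform and Gaussian series of [8].
- Theorem 2 gives matching upper and lower bounds in every $L^r$ for a class of Gaussian processes that includes those of [8]. It rests on Theorem 4, a supremum norm approximation of the posterior that is valid for arbitrary Gaussian priors.
- Theorem 3 removes the boundedness hypothesis on the posterior from [8, Theorem 3], and shows that the resulting rate is best possible. Proposition 2 gives a fixed Gaussian prior for which (1) is the exact rate.

The main idea is to use log-concavity of the posterior. If a log-concave measure, conditioned on a ball, concentrates on a smaller concentric ball, then it does so without conditioning. We may therefore assume from the outset that $\log(p/p_0)$ is uniformly bounded, or uniformly small. No preliminary rate is needed, and this is why no minimal smoothness appears.

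Our results are not adaptive, and Theorems 1 and 2 require $p_0$ to be positive. We do not cover Riemann–Liouville processes of integer smoothness, or nonperiodic Matérn fields in dimension $d\ge2$.

## 2. Main results

Let $T$ be $[0,1]^d$ or the torus $\mathbb T^d$. Let $p_0$ be a positive continuous density on $T$ with law $P_0$, and let $P_n$ be the empirical measure. A random element $W$ of $C(T)$ defines a prior $\Pi$ through

$$p_W=e^W\Big/\int_Te^W .$$

The posterior *contracts at rate* $\varepsilon_n$ in $L^r$ if $\Pi(\|p-p_0\|_r>M_n\varepsilon_n\mid X)\to0$ in $P_0^n$-probability for every $M_n\to\infty$. Throughout, $\alpha>0$ and $s=\alpha+d/2$, and $r'$ is the exponent conjugate to $r$. Constants implicit in $\lesssim$ and $\asymp$ do not depend on $n$ or on wavelet indices.

### 2.1. Function spaces and wavelets

Let $\{\psi_{lk}:l\ge J_0-1\}$, with $J_0\ge2$, be a boundary corrected or periodized Daubechies basis of $L^2(T)$ of regularity greater than $s+1$; see [5] and [9, Chapter 4]. The level $J_0-1$ denotes the scaling functions. Write $f_{lk}=\langle f,\psi_{lk}\rangle$, and let $K_J$ be the projection onto the levels $l<J$. Its range contains the constants and is spanned by $2^{Jd}$ orthonormal scaling functions $\phi_{Jk}$. The Sobolev and Hölder–Zygmund norms are

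$$\|f\|_{H^t}^2=\sum_{l,k}2^{2lt}f_{lk}^2,\qquad \|f\|_{\mathcal C^t}=\sup_{l,k}2^{l(t+d/2)}|f_{lk}|.$$

Put $|c|_{l,r}=2^{ld(1/2-1/r)}\|c\|_{\ell^r}$. Localization of the wavelets gives

$$\Big\|\sum_kc_k\psi_{lk}\Big\|_r\asymp|c|_{l,r},\qquad \Big|\Big(\int|f\psi_{lk}|\Big)_k\Big|_{l,r}\lesssim\|f\|_r.\tag{3}$$

For random coefficients and $2\le r\le\infty$ we have

$$(E|c|_{l,r}^2)^{1/2}\lesssim2^{ld/2}\max_k(E|c_k|^q)^{1/q},\qquad q=\begin{cases}r,&r<\infty,\\ l+1,&r=\infty.\end{cases}\tag{4}$$

### 2.2. Log-concave wavelet series

Let $\theta^0_{lk}$ be the wavelet coefficients of $\log p_0$. Let $W=\sum_{l,k}\theta_{lk}\psi_{lk}$, where the $\theta_{lk}$ are independent with log-concave densities $\pi_{lk}$. We assume that for some $c_0,C_0>0$, all $l,k$ and all $t\in\mathbb R$,

$$\pi_{lk}(\theta^0_{lk}+t)\le\pi_{lk}(\theta^0_{lk})\exp\{\omega_l(C_0-c_02^{ls}|t|)\}.\tag{5}$$

**Theorem 1.** *Let $\alpha>0$ and $\log p_0\in\mathcal C^\alpha$.*

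*(i) If (5) holds with $\omega_l=1$, the posterior contracts at rate $n^{-\alpha/(2\alpha+d)}$ in $L^r$ for every $r<\infty$. In $L^\infty$ it contracts at this rate times $(\log n)^{(\alpha+d)/(2\alpha+d)}$.*

*(ii) If (5) holds with $\omega_l=l$, the posterior contracts at rate $(\log n/n)^{\alpha/(2\alpha+d)}$ in $L^\infty$.*

Let $R=\|\log p_0\|_{\mathcal C^\alpha}$, and let $\xi_{lk}$ be i.i.d. with a log-concave density $\varphi$. Such a density has exponentially decaying tails. Hence (i) applies to $\theta_{lk}=2^{-ls}\xi_{lk}$ whenever $\varphi>0$ on $[-R,R]$. If $\varphi$ is uniform on $[-B,B]$ with $B\ge R$, then (i) and (ii) both apply, so the prior of [8, Proposition 1] attains (2) for all $r$ simultaneously.

Part (ii) also applies to $\theta_{lk}=l^{-1/b}2^{-ls}\xi_{lk}$ with $\varphi(x)\propto e^{-|x|^b/b}$ and $b\ge1$. The case $b=1$ is a Laplace prior. The case $b=2$ is the prior that [8, Theorem 1] treats by conjugacy in white noise.

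### 2.3. Gaussian process priors

Let $W$ be a centered Gaussian element of $C(T)$ whose reproducing kernel Hilbert space (RKHS) $\mathbb H$ contains the constants. Since $p_W$ depends on $W$ only modulo constants, the relevant form is

$$\mathcal E(f,g)=\langle f,g\rangle_{\mathbb H}-\langle f,1\rangle_{\mathbb H}\langle g,1\rangle_{\mathbb H}/\|1\|_{\mathbb H}^2 .$$

Write $\|f\|_{(h)}=\|f\|_{H^s}+h^{-s}\|f\|_2$. For either choice of $T$, let $\rho(x,y)$ be the distance from $x-y$ to $\mathbb Z^d$.

**Condition 1.** $\mathbb H=H^s$ with equivalent norms, and there are $C<\infty$ and $0<\kappa<1/2$ such that:

(a) $|\mathcal E(f,g)|\le C\|f\|_{H^{s+\kappa}}\|g\|_{H^{s-\kappa}}$ for $f\in H^{s+\kappa}$ and $g\in H^s$;

(b) if $f,g\in H^s$ are supported in balls of radius $h$ with centers $x,y\in T$, then

$$|\mathcal E(f,g)|\le C(1+\rho(x,y)/h)^{-d-\kappa}\|f\|_{(h)}\|g\|_{(h)}.$$

**Proposition 1.** *Let $B$ be Brownian motion and let $\xi_k$ be standard normal variables, independent of each other and of the processes below. Condition 1 holds for:*

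*(i) the released Riemann–Liouville process on $[0,1]$, for every noninteger $\alpha>0$,*

$$W(t)=\sum_{k=0}^{[\alpha]}\xi_k\frac{t^k}{k!}+\frac1{\Gamma(s)}\int_0^t(t-z)^{s-1}\,dB(z),$$

*which for $\alpha=1/2,3/2,\dots$ is released Brownian motion or integrated Brownian motion;*

*(ii) $\xi_0$ plus a fractional Brownian motion on $[0,1]$ of Hurst index $\alpha\in(0,1)$;*

*(iii) the Matérn process with spectral density $(1+|\lambda|^2)^{-s}$, for every $\alpha>0$, either restricted to $[0,1]$ or in its periodic version on $\mathbb T^d$.*

We allow a scaling factor $\tau_n>0$ and put

$$h_n=(n\tau_n^2)^{-1/(2\alpha+d)},\qquad v_n=(nh_n^d)^{-1/2},\qquad v_{n,r}=\begin{cases}v_n,&r<\infty,\\ v_n\sqrt{\log n},&r=\infty.\end{cases}$$

**Theorem 2.** *Let $W$ satisfy Condition 1 and let $\Pi$ be the law of $p_{\tau_nW}$, where $h_n+v_n=O(n^{-c})$ for some $c>0$. Let $\log p_0\in\mathcal C^\beta$ with $0<\beta\le\alpha$, and let $1\le r\le\infty$. For $M$ large enough,*

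$$\Pi\big(\|p-p_0\|_r>M(h_n^\beta+v_{n,r})\mid X\big)\to0$$

*in $P_0^n$-probability. If $h_n^\beta=O(v_{n,r})$, then also $\Pi(\|p-p_0\|_r<v_{n,r}/M\mid X)\to0$ in $P_0^n$-probability.*

Take $\beta=\alpha$. For $\tau_n=1$ the exact rate is $n^{-\alpha/(2\alpha+d)}$ if $r<\infty$, and $n^{-\alpha/(2\alpha+d)}\sqrt{\log n}$ if $r=\infty$. For Brownian motion the latter is $n^{-1/4}\sqrt{\log n}$. The choice $\tau_n=(\log n)^{-1/2}$ gives the minimax rate (2) in $L^\infty$.

**Remark 1.** The prior in [8, Proposition 4] is conditioned on $\|W\|_\infty\le c$, with $c>\|\log p_0\|_\infty$. For the processes in (i), $W(0)$ is standard normal and independent of $p_W$ under both prior and posterior. Moreover $W=\log p_W-\log p_W(0)+W(0)$. By Theorem 2, the posterior mass of the conditioning event is therefore bounded away from zero with probability tending to one. So both conclusions hold for the conditioned prior as well.

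### 2.4. A Gaussian prior with slow rates

The assumption $\mathbb H=H^s$ alone does not suffice in Theorem 2. Let $T=[0,1]$ and $e_l=2^{-l/2}\sum_{k=1}^{2^l-1}\psi_{lk}$ for $l\ge J_0$. With i.i.d. standard normal $\xi_{lk}$, put

$$W'=\sum_{l,k}2^{-ls}\xi_{lk}\psi_{lk},\qquad W=W'+\sum_{l\ge J_0}\langle W',e_l\rangle\psi_{l0},\qquad p_0\propto\exp\Big(\sum_{l\ge J_0}2^{-l\alpha}e_l\Big).$$

**Proposition 2.** *Let $\alpha>1$. Then $\mathbb H=H^s$ and $\log p_0\in\mathcal C^\alpha$. For every $2\le r\le\infty$ there is $M$ such that, in $P_0^n$-probability,*

$$\Pi\big(M^{-1}\le n^{(\alpha-1/2+1/r)/(2\alpha+1)}\|p-p_0\|_r\le M\mid X\big)\to1 .$$

## 3. General contraction theorems

We first determine the best rate obtainable from the hypotheses of [8] when $p_0$ is bounded. In Theorem 3 only, $T$ is $[0,1]$ or $\mathbb R$, $p_0$ need not be positive or continuous, and $K_j$ is any sequence of convolution or wavelet projection kernels satisfying [8, Condition 1]. In particular $|K_j(x,y)|\le2^j\Phi(2^j(x-y))$ for a bounded integrable $\Phi$. Given $\varepsilon_n\to0$ with $N_n=n\varepsilon_n^2\to\infty$, put

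$$\delta_n^*=\varepsilon_nN_n^{1/2-1/\bar r}+\varepsilon_n^2N_n^{1-1/r}.$$

**Theorem 3.** *Let $1\le r<\infty$, $2^{J_n}\lesssim N_n$ and $\delta_n\gtrsim\delta_n^*$. Let $p_0$ be bounded, with $\|K_{J_n}p_0-p_0\|_r\lesssim\delta_n$. If $T=\mathbb R$ and $r<2$, let $p_0$ have a moment of some order greater than $(2-r)/r$. Suppose that for some $C>0$ and all large $n$ the priors $\Pi_n$ satisfy:*

*(A) $\Pi_n(\mathcal P_n^c)\le e^{-(C+4)N_n}$ for sets $\mathcal P_n$ with $\sup_{p\in\mathcal P_n}\|K_{J_n}p-p\|_r\lesssim\delta_n$;*

*(B) $\Pi_n\big(P_0\log(p_0/p)\le\varepsilon_n^2,\ P_0\log^2(p_0/p)\le\varepsilon_n^2\big)\ge e^{-CN_n}$.*

*Then $\Pi_n(\|p-p_0\|_r\ge M\delta_n\mid X)\to0$ in $P_0^n$-probability for some $M$.*

*Conversely, for every such sequence $\varepsilon_n$ and every $1\le r\le\infty$, the hypotheses can be met with $\delta_n=\delta_n^*$ and with $\|p-p_0\|_r\gtrsim\delta_n^*$ almost surely under the posterior.*

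Theorem 3 of [8] gives this rate if the posterior is also known to concentrate on a bounded subset of $L^\infty$. Without that knowledge, [8, Theorem 2] gives $\varepsilon_nN_n^{1/2-1/(2r)}$ whenever this tends to zero, which is of larger order than $\delta_n^*$ for all $1<r<\infty$. The moment condition on $\mathcal P_n$ in [8] has also been dropped. For $r=\infty$ and $\delta_n^*\to0$, the upper bound $\delta_n^*$ is already in [8].

Faster rates thus require further information on the prior. Return to the setting of Section 2, and let $W$ be *any* centered Gaussian element of $C(T)$, possibly depending on $n$. Let $\mathbb H_0$ be the RKHS of $W-P_0W$. Let $G_n$ be the reproducing kernel of $\mathbb H_0$ for the inner product

$$\mathcal A_n(f,g)=\langle f,g\rangle_{\mathbb H_0}+nP_0(fg).$$

Define $S_n\phi=n\int G_n(\cdot,y)\phi(y)\,dP_0(y)$, so that

$$\mathcal A_n(S_n\phi,g)=nP_0(\phi g),\qquad g\in\mathbb H_0.\tag{6}$$

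By (6), $S_n$ is a contraction on $L^2(P_0)$. Let $\Lambda_n$ be its norm on $L^\infty$. With $w_0=\log p_0-P_0\log p_0$, put

$$U_n=b_n+V_n+Z_n,\qquad b_n=S_nw_0-w_0,\qquad V_n=\sum_{i=1}^nG_n(\cdot,X_i),$$

where $Z_n$ is centered Gaussian with covariance $G_n$, independent of $X$.

**Theorem 4.** *Let $0<(1+\Lambda_n)\delta\le1/100$, and fix a sample for which $\eta:=\Pr(\|U_n\|_\infty>\delta\mid X)\le1/5$. Given $X$, one can couple $U_n$ with a draw $p$ from $\Pi(\cdot\mid X)$ so that, with probability at least $1-4\eta$,*

$$\Big\|\frac p{p_0}-1-U_n\Big\|_\infty\le110(1+\Lambda_n)\delta^2,\qquad \Big\|\frac p{p_0}-1-U_n\Big\|_{L^2(P_0)}\le110\,\delta^2 .$$

Whenever these errors are negligible, the contraction rate in $L^r$ is the size of $\|U_n\|_r$, and finding it is a linear problem.

### 3.1. Inequalities for log-concave measures

A Borel probability measure $\nu$ on a separable Banach space is log-concave if $\nu(A)\ge\nu(A_1)^t\nu(A_2)^{1-t}$ for all $0<t<1$ and all Borel sets with $A\supset tA_1+(1-t)A_2$. Gaussian measures are log-concave, and so are laws of convergent series with independent log-concave coefficients. The property is preserved under reweighting by a continuous log-concave function [2]. Since

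$$w\mapsto nP_nw-n\log\int e^w$$

is concave, the posterior law of $W$ is log-concave in Theorems 1 and 4.

The first lemma is a conditional variant of Borell's lemma [2].

**Lemma 1.** *Let $\nu$ be log-concave, and let $\mathcal N$ be a Borel seminorm with values in $[0,\infty]$ that is finite $\nu$-almost everywhere. Suppose that $\nu(\mathcal N\le1)>0$ and that $\nu(1<\mathcal N\le3)\le\eta\,\nu(\mathcal N\le1)$ for some $\eta\le1/4$. Then $\nu(\mathcal N>1)\le2\eta$.*

*Proof.* Put $x(t)=\nu(1<\mathcal N\le t)/\nu(\mathcal N\le1)$. For $t\ge3$,

$$\tfrac12\{3<\mathcal N\le t\}+\tfrac12\{\mathcal N\le1\}\subset\{1<\mathcal N\le(t+1)/2\}.$$

Hence $x(t)\le x(3)+x((t+1)/2)^2$. Let $t_0=3$ and $t_{j+1}=2t_j-1$. Since $\eta+4\eta^2\le2\eta$, induction gives $x(t_j)\le2\eta$ for all $j$, and $t_j\to\infty$. ∎

The second lemma uses the synchronous coupling of Langevin diffusions, as in Khudiakova, Maas and Pedrotti [11].

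**Lemma 2.** *Let $\mu$ be a Gaussian measure on a separable Banach space, with Cameron–Martin space $H$. Let $R$ be bounded, with bounded first and second Fréchet derivatives. Suppose that its $H$-gradient $\nabla R$ takes values in a compact convex symmetric set $\mathcal K\subset H$. Then $\mu$ and $\tilde\mu\propto e^{-R}\mu$ have a coupling $(U,\tilde U)$ with $\tilde U-U\in\mathcal K$ almost surely.*

*Proof.* After a translation, $\mu$ is centered. Let $Q_m$ be the projection onto the span of the first $m$ vectors of an orthonormal basis of $H$. Let $\mu_m$ be the standard Gaussian measure on that span, and let $\tilde\mu_m\propto e^{-R}\mu_m$. By the Karhunen–Loève expansion, $\mu_m\to\mu$ and $\tilde\mu_m\to\tilde\mu$ weakly.

On $Q_mH$, start the diffusions

$$dU_t=-U_t\,dt+\sqrt2\,dB_t,\qquad d\tilde U_t=-\big(\tilde U_t+Q_m\nabla R(\tilde U_t)\big)dt+\sqrt2\,dB_t$$

at zero, with the same Brownian motion. Their laws converge to the invariant measures $\mu_m$ and $\tilde\mu_m$, and

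$$\tilde U_t-U_t=-\int_0^te^{-(t-z)}Q_m\nabla R(\tilde U_z)\,dz\in Q_m\mathcal K.$$

A weak limit point as $t\to\infty$ couples $\mu_m$ and $\tilde\mu_m$ with difference in $Q_m\mathcal K$. These couplings are tight because their marginals converge. Since $Q_m$ tends to the identity uniformly on $\mathcal K$, any limit point as $m\to\infty$ has the required property. ∎

### 3.2. Proofs of Theorems 3 and 4

*Proof of Theorem 3.* Write $N=N_n$, $K=K_{J_n}$ and $\hat p=n^{-1}\sum_iK(\cdot,X_i)$. We use the test of [8], with a different bound on its second error. Under our assumptions on $p_0$, it is shown in [8, Section 3.1] that

$$\|\hat p-Kp_0\|_r\lesssim\sqrt{2^{J_n}/n}+\sqrt{2^{J_n(1-2/\bar r)}x/n}+2^{J_n(1-1/r)}x/n$$

with $P_0^n$-probability at least $1-2e^{-x}$. Take $x=N$. For large $M_0$, the test that rejects when $\|\hat p-Kp_0\|_r>M_0\delta_n$ then has first error tending to zero.

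Let $p\in\mathcal P_n$ have law $P$, and suppose $D=\|p-p_0\|_r\ge M\delta_n$. For large $M$ we have $\|K(p-p_0)\|_r\ge D/2$. By duality there is $f$ with $\|f\|_{r'}=1$ such that $g(y)=\int f(x)K(x,y)\,dx$ satisfies $(P-P_0)g\ge D/2$. Young's and Hölder's inequalities give

$$\|g\|_{r'}\lesssim1,\qquad\|g\|_\infty\lesssim N^{1-1/r},\qquad P_0g^2\lesssim N^{1-2/\bar r}.$$

Without any bound on $\|p\|_\infty$, it follows that

$$Pg^2\le P_0g^2+D\|g\|_{r'}\|g\|_\infty\lesssim N^{1-2/\bar r}+DN^{1-1/r}.$$

If $M\ge4M_0$, acceptance implies $(P_n-P_0)g\le D/4$, and so $(P-P_n)g\ge D/4$. By Bernstein's inequality this has $P^n$-probability at most

$$\exp\Big(-\frac{c\,nD^2}{N^{1-2/\bar r}+DN^{1-1/r}}\Big)\le e^{-c'MN}.$$

For large $M$ this is at most $e^{-(C+4)N}$. Such tests, together with (A) and (B), imply contraction by the proof of [7, Theorem 2.1].

For the converse take $p_0=1$ on $[0,1]$, Haar projections, and $2^{J_n}\asymp N$. Let $\Pi_n$ be the point mass at $p=1+t(1_I-|I|)$, where $I=[0,2^{-j})$, $1\le j\le J_n$ and $0<t|I|\le1/2$. Then $Kp=p$ and $\|p-p_0\|_r\ge t|I|^{1/r}/2$. Both divergences in (B) are $\lesssim|I|\min(t,t^2)$. For small $c$, the choices

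$$j=1,\ t=c\varepsilon_n\qquad\text{and}\qquad j=J_n,\ t=c\max(\varepsilon_n\sqrt N,\varepsilon_n^2N)$$

therefore both satisfy (B), and one of them gives $\|p-p_0\|_r\gtrsim\delta_n^*$. ∎

*Proof of Theorem 4.* Put $u=W-P_0W-w_0$, so that $P_0u=0$ and $p_W=p_0e^u/P_0e^u$. The posterior law $\nu$ of $u$ is its prior law reweighted by $\exp(nP_nu-n\log P_0e^u)$. Let $\mu$ be the prior law reweighted by $\exp(nP_nu-nP_0u^2/2)$. Completing the square shows that $\mu$ is the law of $U_n$ given $X$. Its Cameron–Martin space is $(\mathbb H_0,\mathcal A_n)$.

Let $F(t)=e^t-1-t$, so that $0\le F(t)\le t^2$ for $|t|\le1$. Choose a smooth $\vartheta$, constant near $\pm\infty$, with $\vartheta(t)=t$ for $|t|\le6\delta$, $|\vartheta|\le7\delta$ and $0\le\vartheta'\le1$. Define

$$R(u)=n\log\big(1+P_0F(\vartheta(u))\big)-\tfrac n2P_0\vartheta(u)^2 .$$

Then $\tilde\mu\propto e^{-R}\mu$ is proportional to $\nu$ on $\{\|u\|_\infty\le6\delta\}$. The derivative of $R$ in direction $g$ is $nP_0(\phi_ug)$, where

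$$\phi_u=\vartheta'(u)\,\frac{F(\vartheta(u))-\vartheta(u)P_0F(\vartheta(u))}{1+P_0F(\vartheta(u))},\qquad\|\phi_u\|_\infty\le100\delta^2 .$$

By (6), $\nabla R(u)=S_n\phi_u$ lies in $\mathcal K=\{S_n\phi:\|\phi\|_\infty\le100\delta^2\}$. This set is compact in $\mathbb H_0$, because $S_n/n$ is the adjoint of the compact inclusion $\mathbb H_0\to L^2(P_0)$. Lemma 2 gives $\tilde U\sim\tilde\mu$ with

$$\|\tilde U-U_n\|_\infty\le100\Lambda_n\delta^2\le\delta,\qquad\|\tilde U-U_n\|_{L^2(P_0)}\le100\delta^2 .$$

So the ball $B=\{\|u\|_\infty\le2\delta\}$ has $\tilde\mu(B)\ge1-\eta$. By proportionality, $\nu(B)>0$ and $\nu(3B\setminus B)\le\frac54\eta\,\nu(B)$. Lemma 1 gives $\nu(B^c)\le\frac52\eta$. Since $\nu(\cdot\mid B)=\tilde\mu(\cdot\mid B)$, we can extend the coupling by $u\sim\nu$ with $\Pr(u\ne\tilde U)\le\frac52\eta$.

With probability at least $1-4\eta$ we then have $u=\tilde U\in B$. On that event,

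$$\Big|\frac p{p_0}-1-u\Big|=\frac{|F(u)-(1+u)P_0F(u)|}{1+P_0F(u)}\le8\delta^2,$$

and the theorem follows. ∎

## 4. Remaining proofs

### 4.1. Proof of Theorem 1

We begin with a bound for a single coefficient.

**Lemma 3.** *Let $\pi$ be a log-concave density with $\pi(t)\le\pi(0)\exp(C_0\omega-c_0|t|/\sigma)$, where $\omega\ge1$. Let $\ell''\le-c_1n$ on a bounded interval $I\ni0$, and let $t$ have density proportional to $e^\ell\pi1_I$. Put*

$$Y=\big(|t|-(c_1n)^{-1}(|\ell'(0)|-c_0/(2\sigma))_+\big)_+ .$$

*Then $(EY^q)^{1/q}\lesssim\min\{\sqrt{(q+\omega)/n},\,(q+\omega)\sigma\}$ for all $q\ge1$, with a constant depending only on $c_0,c_1,C_0$.*

*Proof.* By concavity, $t(\log\pi)'(t)\le\log\pi(t)-\log\pi(0)\le C_0\omega-c_0|t|/\sigma$. Also $-\operatorname{sgn}(t)\ell'(t)\ge c_1n|t|-|\ell'(0)|$. Hence, on $\{Y>0\}$,

$$-\operatorname{sgn}(t)(\ell+\log\pi)'(t)\ge c_1nY+\frac{c_0}{2\sigma}-\frac{C_0\omega}Y .$$

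Multiply by $Y^{j+1}$, take expectations and integrate by parts. The boundary terms can be dropped, because $\operatorname{sgn}(t)Y^{j+1}$ is nonnegative at the right end of the support and nonpositive at the left. We obtain

$$c_1nEY^{j+2}+\frac{c_0}{2\sigma}EY^{j+1}\le(j+1+C_0\omega)EY^j,\qquad j=0,1,\dots$$

Iterating with either term on the left proves the lemma. ∎

Put $\Delta=W-\log p_0$ and $u=\log(p_W/p_0)$. They differ by a constant, so $u_{lk}=\Delta_{lk}$ for $l\ge J_0$. Fix $0<\gamma<\min(\alpha,1)$ and set

$$\sigma_l=2^{-ls}/\omega_l,\qquad m_{l,q}=\min\{\sqrt{(q+\omega_l)/n},\,(q+\omega_l)\sigma_l\},$$

$$\mathcal N(f)=\max\Big\{\Big\|K_{J_0}f-\int f\Big\|_2,\ \sup_{l\ge J_0}2^{l\gamma}|f_{l\cdot}|_{l,\infty}\Big\}.$$

The computation in Lemma 3, with $\ell=0$, $I=\mathbb R$ and $Y=|t|$, shows that $(E|\Delta_{lk}|^q)^{1/q}\lesssim(q+\omega_l)\sigma_l$ under the prior. By (4), $\sum_l2^{l\gamma}|\Delta_{l\cdot}|_{l,\infty}<\infty$ almost surely. Thus $W\in C(T)$ and $\mathcal N(\Delta)<\infty$ almost surely. By independence, $\{\mathcal N(\Delta)\le3\}$ has positive prior probability.

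We now condition the prior on this event, and let $E$ denote expectation over the data and the resulting posterior. On the event, $u$ is bounded in $\mathcal C^\gamma$ by a fixed constant. In particular $p=p_W$ is bounded above and below.

*Step 1: one coefficient.* Fix $l\ge J_0$ and $k$, and condition on the data and all other coefficients. As a function of $t=\Delta_{lk}$, the log-likelihood satisfies

$$\ell''=-n\operatorname{Var}_p\psi_{lk}\le-c_1n,\qquad \ell'(0)=n\zeta_{lk}-n\langle p^\circ-p_0,\psi_{lk}\rangle .$$

Here $\zeta_{lk}=(P_n-P_0)\psi_{lk}$, and $p^\circ=p_0e^{u^\circ}$ is the density obtained by setting $t=0$.

Write $p^\circ-p_0=\Psi u^\circ$, where $\Psi=p_0\int_0^1e^{zu^\circ}dz$ is bounded in $\mathcal C^\gamma$. Since $\langle u^\circ,\psi_{lk}\rangle=0$, we may subtract from $\Psi$ its value at a point in the support of $\psi_{lk}$. Also $u^\circ=u-u_{lk}\psi_{lk}+c$ with $|c|\lesssim|u_{lk}|\,\|\psi_{lk}\|_1$. Therefore

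$$|\langle p^\circ-p_0,\psi_{lk}\rangle|\lesssim2^{-l\gamma}\int|u^\circ\psi_{lk}|\lesssim2^{-l\gamma}\int|u\psi_{lk}|.$$

By Bernstein's inequality, $|\zeta_{lk}|\lesssim\sqrt{\xi/n}+2^{ld/2}\xi/n$ for a variable $\xi\ge0$ with $\Pr(\xi>x)\le2e^{-x}$. Using $x-a\le x^2/(4a)$, we get

$$\Big(|\zeta_{lk}|-\frac{c_0}{2n\sigma_l}\Big)_+\lesssim\min\{\sqrt{\xi/n},\,\xi\sigma_l\}+\frac{2^{ld/2}}n\,\xi\,1\{\xi>c2^{l\alpha}\}.$$

For $q$ as in (4), the last term has $L^q$-norm $\lesssim2^{-ls}/n\lesssim m_{l,q}$. Combining these bounds with Lemma 3,

$$|u_{lk}|\le Y_{lk}+C2^{-l\gamma}\int|u\psi_{lk}|,\qquad(EY_{lk}^q)^{1/q}\lesssim m_{l,q}.$$

Put $y_{l,r}=|Y_{l\cdot}|_{l,r}$. For $2\le r\le\infty$, (3) and (4) give

$$|u_{l\cdot}|_{l,r}\le y_{l,r}+C2^{-l\gamma}\|u\|_r,\qquad(Ey_{l,r}^2)^{1/2}\lesssim2^{ld/2}m_{l,q}.\tag{7}$$

*Step 2: the $L^2$-norm.* Choose $J$ with $2^{2Js}\asymp n/\omega_J$ and put $\epsilon_n=2^{-J\alpha}$, so that $\omega_J2^{Jd}\asymp n\epsilon_n^2$. By (7),

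$$E\|u-K_Ju\|_2^2\lesssim\epsilon_n^2+2^{-2J\gamma}E\|u\|_2^2.\tag{8}$$

Let $p^*$ be obtained from $p$ by setting $\Delta_{lk}=0$ for all $l<J$. A vector $\theta\in\mathbb R^m$ with log-concave density $f$ satisfies $E\log f(\theta)\ge\log\sup f-m$; see [1]. Apply this to the coefficients of levels $l<J$, given the data and the remaining coefficients. By (5),

$$E\,nP_n\log(p^*/p)\le(1+C_0\omega_J)2^{Jd}\lesssim n\epsilon_n^2 .$$

On the other hand,

$$\begin{aligned}P_n\log\frac{p^*}p&=P_0\log\frac{p_0}p-P_0\log\frac{p_0}{p^*}-(P_n-P_0)K_Ju\\&\ge c\|u\|_2^2-C\|u-K_Ju\|_2^2-\|u\|_2\Big(\sum_{l<J,k}\zeta_{lk}^2\Big)^{1/2}.\end{aligned}$$

The last sum has expectation $\lesssim2^{Jd}/n\lesssim\epsilon_n^2$. With (8), this yields $E\|u\|_2^2\lesssim\epsilon_n^2$ for large $n$.

*Step 3: conclusion.* Sum (7) over $l\ge L$, where $L$ is a constant so large that the terms in $\|u\|_r$ can be absorbed on the left. Since $\|K_Lu\|_r\lesssim\|u\|_2$,

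$$E\|p-p_0\|_r\lesssim E\|u\|_r\lesssim\epsilon_n+\sum_l2^{ld/2}m_{l,q}.$$

Split the sum where the two expressions in $m_{l,q}$ cross. For $\omega_l=1$ this happens at $2^{2ls}\asymp n$ if $r<\infty$, and at $2^{2ls}\asymp n\log n$ if $r=\infty$. For $\omega_l=l$ it happens at $2^{2ls}\asymp n/\log n$. This gives the three rates of the theorem for the conditioned prior, the case $r<2$ following from $r=2$.

It remains to remove the conditioning. By (7) and dominated convergence,

$$E\mathcal N(\Delta)\lesssim E\|u\|_\infty+\sum_l2^{l(\gamma+d/2)}m_{l,l+1}\to0,$$

since the summands tend to zero and are $\lesssim l2^{-l(\alpha-\gamma)}$. Lemma 1 now shows that the original posterior gives $\{\mathcal N(\Delta)\le1\}$ mass tending to one in probability. ∎

### 4.2. Proof of Theorem 2

We apply Theorem 4 to $\tau_nW$. Here $\mathbb H_0=\{f\in H^s:P_0f=0\}$, and

$$\mathcal A_n(f,g)=\tau_n^{-2}\mathcal E(f,g)+nP_0(fg).$$

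We use this formula on all of $H^s$. Then (6) becomes

$$\mathcal A_n(S_n\phi,g)=nP_0\big((\phi-P_0\phi)g\big),\qquad g\in H^s,\tag{9}$$

because both sides vanish for $g=1$.

Choose $J$ with $2^{-J}\asymp h_n$. Note that $\tau_n^{-2}=nh_n^{2s}$ and $v_n=\tau_nh_n^\alpha$. Since $\mathcal E(f,f)+\|f\|_2^2\asymp\|f\|_{H^s}^2$, we have

$$\mathcal A_n(f,f)\asymp\tau_n^{-2}\|f\|_{(h_n)}^2\asymp\|f\|_*^2:=n\sum_{l,k}2^{2s(l-J)_+}f_{lk}^2 .\tag{10}$$

Index the dyadic cubes of side $2^{-J}$ by $k\in(\mathbb Z/2^J\mathbb Z)^d$, and let $|k|$ be the periodic maximum norm. Assign each $\phi_{Ji}$, and each $\psi_{li}$ with $l\ge J$, to a cube that meets its support. Let $\mathcal V_k$ be the closed span in $H^s$ of the functions assigned to cube $k$, and write $f=\sum_kf^k$ with $f^k\in\mathcal V_k$. This decomposition is orthogonal for $\|\cdot\|_*$, and elements of $\mathcal V_k$ are supported within distance $Ch_n$ of cube $k$. Summation over levels and the Cauchy–Schwarz inequality give, respectively,

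$$\|f\|_\infty\lesssim v_n\max_k\|f^k\|_*,\qquad\|g\|_1\lesssim(nv_n)^{-1}\|g\|_*\quad(g\in\mathcal V_k).\tag{11}$$

The random part of $U_n$ is controlled by (10) alone.

**Lemma 4.** *Assume only that $\mathbb H=H^s$ and $h_n+v_n=O(n^{-c})$. For each $1\le r\le\infty$ there is $C$ such that, with probability tending to one, $\|V_n\|_r+\|Z_n\|_r\le Cv_{n,r}$ and $\|Z_n\|_r\ge v_{n,r}/C$.*

*Proof.* For $f\in L^1$ put $g=\int G_n(\cdot,y)f(y)\,dy$. Then

$$\varsigma_f^2:=\operatorname{Var}\langle Z_n,f\rangle=\mathcal A_n(g,g)=\sup\{\langle f,w\rangle^2:w\in\mathbb H_0,\ \mathcal A_n(w,w)\le1\}.\tag{12}$$

Moreover $\langle V_n,f\rangle=\sum_ig(X_i)$, where $P_0g=0$, $nP_0g^2\le\varsigma_f^2$ and, by (11), $\|g\|_\infty\lesssim v_n\varsigma_f$. By Bernstein's inequality, both $\langle V_n,f\rangle$ and $\langle Z_n,f\rangle$ have $L^q$-norm $\lesssim\varsigma_f(\sqrt q+v_nq)$.

For the upper bound we may take $r\ge2$. For $f=\psi_{lk}$, (10) gives $\varsigma_f\lesssim n^{-1/2}2^{-s(l-J)_+}$. Summing (4) over $l$ yields $E\|V_n\|_r+E\|Z_n\|_r\lesssim v_{n,r}$. For $\|f\|_{r'}\le1$, interpolation between $L^2$ and $L^\infty$ in (12) gives

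$$\varsigma_f\lesssim n^{-1/r}v_n^{1-2/r}=h_n^{d/r}v_n=o(v_{n,r}).$$

Let $\varsigma$ be the supremum of these $\varsigma_f$. By Gaussian concentration and by Talagrand's inequality in the form of [8, Section 3.1], each of the two norms is at most twice its mean plus $C\varsigma(\sqrt x+v_nx)$, with probability at least $1-2e^{-x}$. Let $x\to\infty$ slowly.

For the lower bound take $f=\sum_kc_k\psi_{Jk}$, and $w$ proportional to $f-P_0f$ in (12). This gives $\varsigma_f^2\gtrsim\|c\|_{\ell^2}^2/n$. So the level $J$ coefficients of $Z_n$ have covariance at least $c'n^{-1}$ times the identity. By Anderson's inequality their $|\cdot|_{J,r}$-norm is stochastically larger than that of i.i.d. $N(0,c'/n)$ variables. The latter is $\gtrsim v_{n,r}$ with probability tending to one. Now use (3). ∎

To bound $\Lambda_n$ and $b_n$ we need an estimate that does not depend on the number of cubes. Its proof adapts the cutoff argument of Sjöstrand [14].

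**Lemma 5.** *Assume Condition 1. Let $f\in H^s$ satisfy $|\mathcal A_n(f,g)|\le D\|g\|_*$ for all $k$ and all $g\in\mathcal V_k$. Then $\|f\|_\infty\lesssim v_nD$.*

*Proof.* Condition 1(b) and (10) give

$$|\mathcal A_n(f^k,f^{k'})|\lesssim(1+|k-k'|)^{-d-\kappa}\|f^k\|_*\|f^{k'}\|_* .$$

Fix $L\ge2$ and put $m^2=\max_z\sum_{|k-z|\le L}\|f^k\|_*^2$. A ball of radius $L$ is covered by a bounded number of balls of radius $L/2$. So for some $z$ the weights $\chi_k=(1-|k-z|/L)_+$ and the function $\tilde f=\sum_k\chi_kf^k$ satisfy $m^2\lesssim\|\tilde f\|_*^2$, with a constant independent of $L$. We have the identity

$$\mathcal A_n(\tilde f,\tilde f)=\sum_k\chi_k^2\mathcal A_n(f,f^k)-\frac12\sum_{k,k'}(\chi_k-\chi_{k'})^2\mathcal A_n(f^k,f^{k'}).$$

The first sum is at most $D(2L+1)^{d/2}m$. In the second, a term vanishes unless $k$ or $k'$ is within distance $L$ of $z$. Applying Cauchy–Schwarz for each fixed $i=k-k'$ gives

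$$m^2\lesssim DL^{d/2}m+m^2\sum_{i\in\mathbb Z^d}\min(1,|i|/L)^2(1+|i|)^{-d-\kappa}.$$

The series tends to zero as $L\to\infty$. For a large fixed $L$ we get $m\lesssim D$, and (11) finishes the proof. ∎

If $\|\phi\|_\infty\le1$, then by (9) and (11) the lemma applies to $S_n\phi$ with $D\lesssim1/v_n$. Hence

$$\Lambda_n\lesssim1.\tag{13}$$

For the bias put $f=K_Jw_0-P_0K_Jw_0$, so that $\|f-w_0\|_\infty\lesssim h_n^\beta$. By (9),

$$\mathcal A_n(f-S_nf,g)=\tau_n^{-2}\mathcal E(K_Jw_0,g),\qquad g\in H^s.\tag{14}$$

Let $g\in\mathcal V_k$, let $y$ be a point of cube $k$, and let $x_{li}$ be a point in the support of $\psi_{li}$. We have $\|g\|_{H^{s-\kappa}}\lesssim h_n^\kappa\|g\|_{(h_n)}$. For $l<J$, part (a) of Condition 1, and part (b) with $h\asymp2^{-l}$, give

$$|\mathcal E(\psi_{li},g)|\lesssim2^{ls}\|g\|_{(h_n)}\min\big\{2^{-(J-l)\kappa},\,(1+2^l\rho(x_{li},y))^{-d-\kappa}\big\}.$$

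Choose $t>0$ with $(1-t)(d+\kappa)>d$. Since $\min(a,b)\le a^tb^{1-t}$, the sum of these minima over $i$ is $\lesssim2^{-(J-l)\kappa t}$. The coefficients of $w_0$ are $O(2^{-l(\beta+d/2)})$, so

$$|\mathcal E(K_Jw_0,g)|\lesssim\sum_{l<J}2^{l(\alpha-\beta)}2^{-(J-l)\kappa t}\|g\|_{(h_n)}\lesssim h_n^{\beta-\alpha}\tau_n\|g\|_* .$$

By (14), Lemma 5 applies to $f-S_nf$ with $D\lesssim h_n^\beta/v_n$. Together with (13), this gives $\|b_n\|_\infty\lesssim h_n^\beta$.

Now take $\delta=C(h_n^\beta+v_{n,\infty})$ in Theorem 4, with $C$ large. Then $(1+\Lambda_n)\delta\to0$, and $\eta\to0$ in probability by Lemma 4. The approximation error is $O(\delta^2)=o(h_n^\beta+v_n)$. The upper bound therefore follows from Lemma 4 and the bound on $b_n$.

For the lower bound, Anderson's inequality gives $\Pr(\|U_n\|_r\le x\mid X)\le\Pr(\|Z_n\|_r\le x)$ for all $x$. If $h_n^\beta=O(v_{n,r})$, the approximation error is $o(v_{n,r})$, and Lemma 4 applies again. ∎

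### 4.3. Proof of Proposition 1

When checking (b), we normalize $\|f\|_{(h)}=\|g\|_{(h)}=1$, so that $\|f\|_1+\|g\|_1\lesssim h^{\alpha+d}$. We may assume $\rho=\rho(x,y)\ge20h$, since otherwise Cauchy–Schwarz suffices.

*Riemann–Liouville processes.* Let $I^s$ be fractional integration from $0$, and let $D^s$ be its inverse. Let $Qf$ be the Taylor polynomial of $f$ at $0$ of degree $[\alpha]$, and put $\mathcal Df=D^s(f-Qf)$. The RKHS is the sum of $I^sL^2$ and the polynomials of degree at most $[\alpha]$ (compare [16]), and

$$\mathcal E(f,g)=\sum_{k=1}^{[\alpha]}f^{(k)}(0)g^{(k)}(0)+\int_0^1\mathcal Df\,\mathcal Dg .$$

Let $H^t_+$ consist of the restrictions to $(-\infty,1)$ of the elements of $H^t(\mathbb R)$ supported in $[0,\infty)$. Conjugation by $e^{-x}$ turns $I^s$ into the Fourier multiplier $(1+i\lambda)^{-s}$. This multiplier and its inverse both have kernels supported in $[0,\infty)$, so $I^s:H_+^t\to H_+^{t+s}$ is an isomorphism.

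For $|t|<\operatorname{dist}(\alpha,\mathbb Z)$ we have $H_+^t=H^t(0,1)$, with dual $H^{-t}(0,1)$, and $H_+^{s+t}=\{f\in H^{s+t}(0,1):Qf=0\}$; see [12, Chapter 1, §11]. Taking $t=0$ gives $\mathbb H=H^s$. Taking $t=\pm\kappa$, with $\kappa$ small, gives (a).

For (b) let $x<y$. Then $Qg=0$ and $\mathcal Dg$ vanishes on $[0,y-h)$, so $\mathcal E(f,g)=\int_{y-h}^1\mathcal Df\,D^sg$. For $t>x+h$,

$$\mathcal Df(t)=\frac1{\Gamma(-s)}\int f(z)(t-z)^{-s-1}dz-\sum_{k=0}^{[\alpha]}\frac{f^{(k)}(0)\,t^{k-s}}{\Gamma(k+1-s)}.$$

Both terms are zero if $s$ is an integer. In general, the first term has norm $\lesssim\|f\|_1\rho^{-s-1/2}\lesssim(h/\rho)^{\alpha+1}$ in $L^2(y-h,1)$.

The second term is present only if $x\le h$. In that case $y\ge\rho$ and $1-y\ge\rho-h$, and $|f^{(k)}(0)|\lesssim h^{\alpha-k}$ by interpolation. Let $\chi$ be a smooth cutoff at scale $\rho$, equal to $1$ for $|t-y|\le\rho/4$ and to $0$ for $|t-y|\ge\rho/2$. By scaling, the adjoint of $D^s$ maps $\chi(t)t^{k-s}$ to a function bounded by $C\rho^{k-2s}$. For $t\ge y+\rho/4$ we have $|D^sg(t)|\lesssim\|g\|_1(t-y)^{-s-1}$. Splitting the integral with $\chi$ gives

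$$h^{\alpha-k}\Big|\int_{y-h}^1t^{k-s}D^sg(t)\,dt\Big|\lesssim h^{\alpha-k}\|g\|_1\rho^{k-2s}\lesssim(h/\rho)^{2\alpha+1-k}\le(h/\rho)^{\alpha+1}.$$

This proves (b) for $\kappa\le\alpha$.

*Periodic Matérn processes.* Here $\mathcal E(f,g)=\langle Af,g\rangle-\int f\int g$, where $A$ has symbol $(1+|\lambda|^2)^s$. So $\mathbb H=H^s$ and (a) holds. Away from the origin, the kernel of $A$ on $\mathbb R^d$ is $O(|z|^{-d-2s})$. After periodization we obtain

$$|\mathcal E(f,g)|\lesssim\rho^{-d-2s}\|f\|_1\|g\|_1\lesssim(h/\rho)^{2\alpha+2d}.$$

*Matérn processes and fractional Brownian motion on $[0,1]$.* Let $\mathcal H$ be the RKHS of the process on $\mathbb R$, taken modulo constants for fractional Brownian motion. Up to a constant factor, its inner product is $\langle Af,g\rangle$, where $A$ has symbol $(1+\lambda^2)^s$ or $|\lambda|^{2s}$. In both cases the kernel of $A$ is $O(|z|^{-1-2s})$ away from the origin, and $H^s(\mathbb R)\subset\mathcal H\subset H^s_{\rm loc}$. Restriction to $[0,1]$ gives $\mathbb H=H^s$.

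For small $|t|$, the covariance operator maps $(H^{s-t})^*$ boundedly into $H^{s+t}$. For the Matérn process this follows from its spectral density. In the other case the covariance is $1+(x^{2\alpha}+y^{2\alpha}-|x-y|^{2\alpha})/2$. Here $x^{2\alpha}\in H^{s+t}$ for $t<\alpha$, and a smooth truncation of $|x|^{2\alpha}$ has Fourier transform $O((1+|\lambda|)^{-2s})$.

At $t=0$ the covariance operator is the Riesz isomorphism of $\mathbb H$. By Šneĭberg's theorem [15], an operator between complex interpolation scales that is invertible at an interior parameter is invertible at nearby parameters. Hence $|\langle f,g\rangle_{\mathbb H}|\lesssim\|f\|_{H^{s+\kappa}}\|g\|_{H^{s-\kappa}}$ for small $\kappa>0$. Applying this also with $f=1$ gives (a).

For (b), let $\mathsf P$ be the orthogonal projection of $\mathcal H$ onto the functions that are constant on $[0,1]$. For any extensions $\tilde f,\tilde g\in\mathcal H$ of $f,g$,

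$$\mathcal E(f,g)=\langle\tilde f,\tilde g\rangle_{\mathcal H}-\langle\mathsf P\tilde f,\mathsf P\tilde g\rangle_{\mathcal H}.\tag{15}$$

Use a Sobolev extension operator followed by a cutoff at scale $h$. Then $\tilde f$ is supported in $[x-2h,x+2h]$, with $\|\tilde f\|_{\mathcal H}\lesssim1$ and $\|\tilde f\|_1\lesssim h^{\alpha+1}$, and likewise for $\tilde g$. The first term of (15) is $\lesssim(h/\rho)^{2\alpha+2}$.

Let $\rho_x=\min(x,1-x)$, and let $w$ be a unit vector of $\mathcal H$ equal to a constant $c$ on $[0,1]$. We have $|c|\lesssim1$, taking $c=0$ in the fractional Brownian case. Moreover

$$|w(z)-c|\lesssim\operatorname{dist}(z,[0,1])^\alpha .$$

For fractional Brownian motion this is the Hölder bound on its RKHS. For the Matérn process it follows from $H^s\subset\mathcal C^\alpha$: near the interval, use a finite difference of order $[\alpha]+1$ whose nodes other than $z$ lie in $[0,1]$, and far from it use boundedness of $w$. If $\rho_x\ge4h$, then

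$$|\langle\tilde f,w\rangle_{\mathcal H}|\lesssim\|\tilde f\|_1\Big(1+\int_{|z-x|\ge\rho_x}|z-x|^{\alpha-1-2s}dz\Big)\lesssim(h/\rho_x)^{\alpha+1}.$$

Thus $\|\mathsf P\tilde f\|_{\mathcal H}\lesssim(1+\rho_x/h)^{-\alpha-1}$ for every $x$, and similarly for $\tilde g$. Since $\rho\le\rho_x+\rho_y$, the second term of (15) is $\lesssim(1+\rho/h)^{-\alpha-1}$. ∎

### 4.4. Proof of Proposition 2

The RKHS norm of $f$ is $\|f-\sum_l\langle f,e_l\rangle\psi_{l0}\|_{H^s}$, which is equivalent to $\|f\|_{H^s}$. The coefficients of $\log p_0$ are $O(2^{-ls})$, so $\log p_0\in\mathcal C^\alpha$. We may use (9)–(11), (14) and Lemma 4 with $\tau_n=1$, $h=h_n=n^{-1/(2\alpha+1)}$ and $v_n=h^\alpha$.

By (6), $\|S_n\phi\|_*\lesssim\sqrt n\|\phi\|_2$, and so $\Lambda_n\lesssim h^{-1/2}$. Since $\|K_Jw_0\|_{H^s}\lesssim h^{-1/2}$, equation (14) gives $\|f-S_nf\|_*\lesssim h^{-1/2}$. It follows that

$$\|b_n\|_2\lesssim h^\alpha,\qquad\|b_n\|_\infty\lesssim h^{\alpha-1/2}.$$

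As $\alpha>1$, Theorem 4 applies with $\delta=Ch^{\alpha-1/2}$. Its error is $o(\delta)$ in $L^\infty$ and $O(h^{2\alpha-1})=o(h^\alpha)$ in $L^2$. Interpolation between these two norms gives the upper bound $Ch^{\alpha-1/2+1/r}$.

For the lower bound, apply (9) with $\phi=w_0$ and $g=\psi_{l0}$:

$$nP_0(b_n\psi_{l0})=-\mathcal E(w_0+b_n,\psi_{l0})=2^{2ls}\langle w_0+b_n,e_l-\psi_{l0}\rangle\ge2^{2ls}\big(2^{-l\alpha-1}-2\|b_n\|_2\big).$$

Take $l=J-L$, with $L$ a large constant. Then $P_0(b_n\psi_{l0})\gtrsim h^\alpha$. By the variance bounds in Lemma 4, $P_0((V_n+Z_n)\psi_{l0})=O_P(n^{-1/2})=o_P(h^\alpha)$. The $L^2$-bound of Theorem 4 therefore shows that the event $\langle p-p_0,\psi_{l0}\rangle\ge ch^\alpha$ has posterior mass tending to one in probability, for some $c>0$. On that event Hölder's inequality gives

$$\|p-p_0\|_r\ge ch^\alpha/\|\psi_{l0}\|_{r'}\gtrsim h^{\alpha-1/2+1/r}.\qquad∎$$
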